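\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\te}{\otimes}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\NS}{NS}
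\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Irreducibility in arbitrary rank]{Irreducibility, interpolation and sheaves of arbitrary rank on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gieseker, Li and O'Grady showed that the moduli space of semistable sheaves on a smooth complex projective surface is irreducible and generically smooth once the discriminant exceeds a bound depending on the rank. In this paper, we prove that the bound can be chosen independently of the rank. For sheaves with $c_1=0$, this means that $c_2$ only needs to grow linearly with the rank, which is optimal. We prove the same result for the stack of sheaves whose Harder-Narasimhan slopes lie in a bounded interval, which plays the role of the stack of prioritary sheaves on the plane. As a consequence, we obtain a weak Brill-Noether theorem that is uniform in the rank, and we construct stable bundles satisfying interpolation for a zero-dimensional scheme on any surface.
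\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many questions about a surface and its Hilbert schemes of points are answered by finding a vector bundle with prescribed cohomology. The question usually dictates the slope and discriminant of the bundle, while the rank has to be taken large. In this paper, we prove that moduli spaces of sheaves on an arbitrary surface stay irreducible and of the expected dimension in this regime, provided that the discriminant exceeds one fixed constant. We start by fixing notation.

Let $X$ be a smooth complex projective surface with canonical class $K$, and let $H$ be a very ample divisor. A \emph{class} $v$ consists of a rank $r\geq 1$, a first Chern class in $\NS(X)$ and a second Chern class. Its \emph{total slope}, \emph{slope} and \emph{discriminant} are
$$\nu=\frac{c_1}{r},\qquad \mu=\nu\cdot H,\qquad \Delta=\frac{\nu^2}{2}-\frac{\ch_2}{r}.$$
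Let $M(v)$ be the moduli space of Gieseker semistable sheaves of class $v$, and put $P(\nu)=\chi(\OO_X)+\frac12\nu\cdot(\nu-K)$.

\begin{definition}[\cite{CH}]
A vector bundle $E$ \emph{satisfies interpolation} for a zero-dimensional scheme $Z\subset X$ if all the cohomology of $E\te\cI_Z$ vanishes.
\end{definition}

Such a bundle has $\Delta=P(\nu)-\operatorname{length}(Z)$. Coskun and Huizenga \cite{CH} determine the possible slopes when $Z\subset\PP^2$ is a monomial scheme, and Huizenga \cite{Huizenga} treats general points of $\PP^2$. These arguments fix $\nu$ and $\Delta$ and let the rank grow. They rely on theorems that hold on $\PP^2$ in every rank: the classification of stable sheaves \cite{DLP}, the irreducibility of the stack of prioritary sheaves \cite{HirschowitzLaszlo}, and the computation of the cohomology of its general member \cite{GH}.

Irreducibility in all ranks is also known for some special surfaces, such as birationally ruled surfaces with suitable polarizations \cite{Walter} and abelian surfaces \cite{Yoshioka}. In general, moduli spaces of small discriminant can be reducible or disconnected \cite{MS,CHK}. For large discriminant, Donaldson, Friedman and Zuo proved generic smoothness in rank two \cite{Donaldson,Friedman,Zuo}. Gieseker and Li \cite{GL1,GL2} and O'Grady \cite{OGrady} proved irreducibility and generic smoothness in each fixed rank, and Langer \cite{Langer} gave effective versions in any characteristic. The lower bounds on $\Delta$ in these theorems depend on the rank, so they give no information when $\Delta$ is fixed and the rank grows.

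\begin{problem}
Is there a bound on the discriminant, independent of the rank, above which $M(v)$ is irreducible and generically smooth?
\end{problem}

The answer is yes for every surface.

\begin{theorem}\label{thm-main}
There is a constant $\Delta_0=\Delta_0(X,H)$ with the following property. If $v$ has any rank $r\geq2$ and $\Delta\geq\Delta_0$, then $M(v)$ is a nonempty, irreducible, normal variety of the expected dimension
$$2r^2\Delta-(r^2-1)\chi(\OO_X)+q(X).$$
Its stable locus is a local complete intersection, and its general member is a slope stable vector bundle $E$ with $\Ext^2(E,E)_0=0$.
\end{theorem}

\begin{example}
If $c_1=0$, then $\Delta=c_2/r$, and the theorem applies when $c_2\geq\Delta_0r$. On $\PP^2$ the moduli space is empty for $0<c_2<r$ by \cite{DLP}. The linear dependence on the rank is therefore optimal.
\end{example}

We prove a stronger statement that includes unstable sheaves. The \emph{spread} of a torsion-free sheaf is the difference $\mu_{\max}-\mu_{\min}$ between its extreme Harder-Narasimhan slopes. Let $\cM_b(v)$ be the stack of torsion-free sheaves of class $v$ and spread at most $b$.

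\begin{theorem}\label{thm-stack}
For every $b\geq0$ there is a constant $\Delta_0(b)$, depending only on $X$, $H$ and $b$, such that the following holds for all classes with $\Delta\geq\Delta_0(b)$. The stack $\cM_b(v)$ is nonempty, irreducible, normal and a local complete intersection of dimension $r^2(2\Delta-\chi(\OO_X))+p_g(X)$. Its general member is slope stable and unobstructed, and is locally free if $r\geq2$.
\end{theorem}

Thus one can compute the cohomology of a general stable bundle by specializing to an elementary modification of a direct sum, just as one does with prioritary sheaves on the plane. This gives two applications. The first is an analogue of the theorem of G\"ottsche and Hirschowitz \cite{GH}.

\begin{corollary}\label{cor-BN}
There are constants $\Delta_0$ and $m_0$, depending only on $(X,H)$, such that if $\Delta\geq\Delta_0$ and $\nu-m_0H$ is nef, then the general sheaf in $M(v)$ has at most one nonzero cohomology group.
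\end{corollary}

The second is an analogue of \cite[Theorem 3.8]{CH}, which says that interpolation on $\PP^2$ persists when the slope increases.

\begin{corollary}\label{cor-interp}
There is a constant $\Delta_0=\Delta_0(X,H)$ with the following property. Let $Z\subset X$ be a zero-dimensional scheme of length $n$. Let $E_0$ be a slope semistable bundle with $\mu(E_0)>(K+H)\cdot H$ and $H^1(E_0\te\cI_Z)=0$. Let $t\geq0$ be rational, put $\nu=\nu(E_0)+tH$, and assume that $\Delta=P(\nu)-n\geq\Delta_0$. Then for every sufficiently divisible $r$, there is a class $v$ with invariants $(r,\nu,\Delta)$ such that the general member of $M(v)$ is a stable bundle satisfying interpolation for $Z$.
\end{corollary}

For any $Z$ we may take $E_0=\OO_X(mH)$ with $m\gg0$, so stable bundles with interpolation exist on every surface. We do not determine their minimal slope, and we do not compute the constants in these statements.

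The difficult part of Theorem \ref{thm-stack} is generic smoothness. Suppose that a family of nearly the expected dimension consists of bundles $V$ with a nonzero traceless map $V\to V\te K$. Following Donaldson, Friedman and Zuo, we study the tangent space of the family. It has codimension $O(r^2)$ in $H^1(\sEnd V)$, which has dimension about $2r^2\Delta$. We draw two incompatible conclusions from this. First, the twist of $\sEnd V$ by a suitable multiple of $\sqrt\Delta\,H$ has very little $H^1$. Second, one twisted endomorphism generates many others, so the twists of $\sEnd V$ have almost as many sections as those of a trivial bundle. The new point is that the errors in both estimates are bounded independently of the rank after dividing by $r^2$. We then obtain irreducibility by combining O'Grady's method for reaching the boundary with an induction that reduces the rank by a fixed factor.

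The paper is organized as follows. We collect standard facts in \S\ref{sec-prelim}. In \S\ref{sec-induction}, we set up the induction and give a roadmap for the proof of generic smoothness. In \S\ref{sec-curves}, we control the restrictions of $V$ to curves. The two estimates are proved in \S\ref{sec-regularity} and \S\ref{sec-endo}. We prove irreducibility in \S\ref{sec-irred} and the two corollaries in \S\ref{sec-interp}.

\section{Preliminaries}\label{sec-prelim}

In this section, we recall what we need about stability and moduli of sheaves. Our general reference is \cite{HuybrechtsLehn}. The words stable and semistable refer to the slope $\mu$ unless we say otherwise. We put $d=H^2$ and write $E(k)$ for $E\te\OO_X(kH)$. A \emph{constant} is a number depending only on $(X,H)$. The letter $c$ denotes a positive constant that may change from one occurrence to the next.

\subsection{Stability}
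The Riemann-Roch formula reads
\begin{equation}\label{eq-RR}
\chi(E,F)=r(E)r(F)\big(P(\nu(F)-\nu(E))-\Delta(E)-\Delta(F)\big).
\end{equation}
If $E$ has a filtration with torsion-free quotients of invariants $(r_i,\nu_i,\Delta_i)$, then
\begin{equation}\label{eq-disc}
r\Delta=\sum_i r_i\Delta_i-\frac1{2r}\sum_{i<j}r_ir_j(\nu_i-\nu_j)^2.
\end{equation}
Semistable sheaves satisfy the Bogomolov inequality $\Delta\geq0$. By \eqref{eq-disc} and the Hodge index theorem, a sheaf of spread at most $b$ has $\Delta\geq-cb^2$. Tensor products of semistable sheaves are semistable modulo torsion, on $X$ and on smooth curves. A semistable bundle of slope $m$ on a curve has at most $\max(m+1,0)$ sections per unit of rank.

\begin{lemma}\label{lem-hom}
If $G$ is torsion-free and $\mu_{\max}(G)\leq m$ with $m\geq0$, then $h^0(G)\leq(m+1)^2\rk G$. Consequently, if $E$ and $F$ are torsion-free and $\mu_{\max}(F)-\mu_{\min}(E)\leq b$ with $b\geq 0$, then
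$$\ext^2(F,E)=\hom(E,F\te K)\leq c(b+1)^2r(E)r(F).$$
\end{lemma}
\begin{proof}
We may replace $G$ by the subsheaf generated by its sections. Its restriction to a general $C\in|H|$ is a globally generated bundle of degree at most $m\rk G$. Hence $h^0(G(-j)|_C)\leq(m+1)\rk G$ for $j\geq0$. Since $H^0(G(-j))=0$ for $j>m$, summing over $j$ gives the first claim. For the second, take $G=\mathcal{H}om(E,F\te K)$.
\end{proof}

We use a variant of O'Grady's strengthened notion of stability. Let $E$ be semistable of rank $r$ and let $b\geq0$. For a subsheaf $F$ of rank $\rho$, put
$$\theta_b(F)=\rho\big(\mu(F)-\mu(E)\big)+b\,\frac{\rho(r-\rho)}r,$$
with $\theta_b(0)=0$. We call $E$ \emph{$b$-stable} if $\theta_b(F)<0$ whenever $0<\rho<r$. Equivalently, $\mu(E/F)-\mu(F)>b$ for all such $F$.

\begin{lemma}\label{lem-optimal}
If $E$ is semistable but not $b$-stable, then $\theta_b$ attains its maximum at a saturated subsheaf $F$ of rank $0<\rho<r$. All Harder-Narasimhan slopes of $F$ and $E/F$ are within $b$ of $\mu(E)$.
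\end{lemma}
\begin{proof}
The first claim holds because $\theta_b(0)=\theta_b(E)=0$. The function $\rho(r-\rho)/r$ is $1$-Lipschitz on $[0,r]$. Comparing $F$ with smaller and larger subsheaves gives $\mu_{\min}(F)\geq\mu(E)-b$ and $\mu_{\max}(E/F)\leq\mu(E)+b$. Finally, $\mu_{\max}(F)\leq\mu(E)\leq\mu_{\min}(E/F)$.
\end{proof}

\subsection{Moduli stacks}
The stack $\cM_b(v)$ is of finite type and is open in the stack of coherent sheaves. Its expected dimension is
$$e(v)=-\chi(v,v)+p_g=r^2(2\Delta-\chi(\OO_X))+p_g.$$
The versal deformation space of $E$ is cut out in $\Ext^1(E,E)$ by $\dim\Ext^2(E,E)_0$ equations, where the subscript denotes the kernel of the trace. We call $E$ \emph{obstructed} if this group is nonzero. By Lemma \ref{lem-hom},
\begin{equation}\label{eq-crude}
e(v)\leq\dim_E\cM_b(v)\leq e(v)+c(b+1)^2r^2.
\end{equation}
Where equality holds on the left, the stack is a local complete intersection. We use the following theorem only for bounded ranks.

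\begin{theorem}[{\cite{GL2,OGrady}, see \cite[Chapter 9]{HuybrechtsLehn}}]\label{thm-classical}
Fix $r\geq2$. If $\Delta$ is sufficiently large in terms of $X$, $H$ and $r$, then $M(v)$ is irreducible of the expected dimension, and the obstructed stable sheaves have codimension at least two.
\end{theorem}

The theorem is usually stated for a fixed determinant. Up to twisting by line bundles there are only finitely many determinants in each rank, so the form above follows.

\subsection{Elementary modifications}\label{ss-elem}
A subsheaf of colength $l$ in a torsion-free sheaf $E$ has the same Harder-Narasimhan slopes as $E$ and has discriminant $\Delta(E)+l/r$. These subsheaves form a connected projective family, since each is obtained by $l$ successive choices of a point of $X$ and a hyperplane in the fiber. If $E$ is locally free, the family has dimension $l(r+1)$ \cite{EL}. Passing to a general subsheaf of colength one never changes $H^2$. If $h^0(E)>0$, it lowers $h^0$ by one and does not change $H^1$.

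\section{The inductive structure}\label{sec-induction}

In this section, we formulate generic smoothness in a way suited to induction and outline its proof. The factors of a filtration can have smaller discriminant than the sheaf itself, so the inductive statement must cover all discriminants. We allow an excess dimension that decreases slowly to zero.

Using \eqref{eq-crude}, fix a constant $\eta_0$ such that $\dim\cM_0(v)\leq e(v)+\eta_0r^2-2$ for all $v$. Given a number $\Delta_1$, define
$$\eta(\Delta)=\min\Big\{\eta_0,\ \tfrac14\max(\Delta_1-\Delta,0)\Big\},\qquad f(v)=e(v)+r^2\eta(\Delta).$$
The function $\eta$ is nonincreasing, $\frac14$-Lipschitz and bounded by $\eta_0$. No constant in \S\S\ref{sec-induction}--\ref{sec-endo} depends on $\Delta_1$, apart from the thresholds in Corollary \ref{cor-normal}.

Call $v$ \emph{good} if the obstructed locus in $\cM_0(v)$ has dimension at most $f(v)-2$. A good class satisfies $\dim\cM_0(v)\leq f(v)$. Classes of rank one are good, and so are classes with $\Delta\leq\Delta_1-4\eta_0$.

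\begin{theorem}\label{thm-good}
If $\Delta_1$ is sufficiently large, then every class is good.
\end{theorem}

\subsection{Two dimension counts}

\begin{lemma}\label{lem-filtration}
There is a constant $c$ with the following property. Suppose that all classes of rank less than $r$ are good, and that $v$ has rank $r$ and $\Delta\geq c(b+1)^2$. Then the sheaves in $\cM_b(v)$ that are not semistable, and the semistable sheaves that are not $b$-stable, form a locus of dimension at most $f(v)-2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-optimal}, such a sheaf has a filtration with at least two semistable quotients $F_i$, whose slopes differ by at most $2b$. Fix their classes $v_i$, with invariants $(r_i,\nu_i,\Delta_{(i)})$. Let $a$ be an index of largest rank, and put $\delta=r-r_a\geq1$. Then $\sum_{i<j}r_ir_j\leq\delta r$ and $\sum_{i\neq a}r_i^2\leq\delta r$.

The stack of extensions of a sheaf $G$ by a sheaf $F$ has dimension $-\chi(G,F)+\ext^2(G,F)$. We use goodness for $v_a$, the bound \eqref{eq-crude} for the other $v_i$, and Lemma \ref{lem-hom} for the $\Ext^2$ groups. It follows that the stack of filtrations has dimension at most
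\begin{equation}\label{eq-filt}
e(v)+r_a^2\eta(\Delta_{(a)})+\sum_{i<j}\chi(v_i,v_j)+c(b+1)^2\delta r.
\end{equation}
Let $-q_{ij}\leq0$ be the square of the component of $\nu_j-\nu_i$ orthogonal to $H$. Then $P(\nu_j-\nu_i)\leq c(b+1)^2-q_{ij}/4$. Put
$$Y=\sum_{i\neq a}r_i\Delta_{(i)}+\frac1{2r}\sum_{i<j}r_ir_jq_{ij}\geq0.$$
By \eqref{eq-disc}, we have $r_a\Delta_{(a)}+Y\geq r\Delta$. Since $r-r_i\geq r/2$ for $i\neq a$, formula \eqref{eq-RR} gives
$$\sum_{i<j}\chi(v_i,v_j)\leq-\delta r_a\Delta_{(a)}-\frac{rY}2+c(b+1)^2\delta r.$$
Also $r_a(\Delta-\Delta_{(a)})\leq Y$, so $r_a^2\eta(\Delta_{(a)})\leq r^2\eta(\Delta)+rY/4$. Finally,
$$\delta r_a\Delta_{(a)}+\frac{rY}4\geq\frac\delta4(r_a\Delta_{(a)}+Y)\geq\frac{\delta r\Delta}4.$$
Therefore \eqref{eq-filt} is at most $f(v)-\delta r\big(\Delta/4-c(b+1)^2\big)$.
\end{proof}

\begin{lemma}\label{lem-locfree}
Let $r\geq2$. Suppose that all classes of rank $r$ with smaller discriminant than $v$ are good. Then the sheaves in $\cM_0(v)$ that are not locally free form a locus of dimension at most $f(v)-(\frac34r-1)$.
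\end{lemma}
\begin{proof}
If $E$ has colength $l\geq1$ in its double dual, then $E^{**}$ is semistable of discriminant $\Delta-l/r$. These double duals depend on at most $f(v)-2rl+rl/4$ parameters, and the choice of $E$ adds $l(r+1)$.
\end{proof}

\begin{corollary}[assuming Theorem \ref{thm-good}]\label{cor-normal}
For every $b$ there is a number $\Delta_1(b)$, independent of the rank, such that the following holds for $\Delta\geq\Delta_1(b)$. The stack $\cM_b(v)$ is a normal local complete intersection of pure dimension $e(v)$. The general member of each component is stable and unobstructed, and is locally free if $r\geq2$.
\end{corollary}
\begin{proof}
For $\Delta\geq\Delta_1$ we have $f(v)=e(v)$. By Theorem \ref{thm-good} and Lemma \ref{lem-filtration}, all sheaves outside a locus of dimension $e(v)-2$ are stable and unobstructed. Now apply \eqref{eq-crude}, Serre's criterion and Lemma \ref{lem-locfree}.
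\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm-good}}\label{ss-setup}
Suppose that the theorem fails for arbitrarily large $\Delta_1$. Given such a $\Delta_1$, choose a class $v$ that is not good, with $r$ minimal and then $\Delta$ minimal. After twisting, we may assume that $\nu$ lies in a fixed bounded set. There is an integral locally closed substack $W\subset\cM_0(v)$ of obstructed sheaves with
$$\dim W\geq f(v)-1.$$
Let $V$ be a very general member of $W$.

Since $\Delta>\Delta_1-4\eta_0$, we may take $\Delta$ as large as we like. By Lemma \ref{lem-filtration}, we may assume that $V$ is $b$-stable for any prescribed constant $b$. Theorem \ref{thm-classical} then allows us to take $r$ as large as we like, and $V$ is locally free by Lemma \ref{lem-locfree}. The duals $V^*$ form a family with the same properties. Put $A=\sEnd V$. We keep this notation through \S\ref{sec-endo}, and prove two estimates.

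\begin{proposition}\label{prop-upper}
There is a constant $\lambda\geq1$ such that, with $u=\lceil\lambda\sqrt\Delta\rceil$, we have $h^1(A(12u))\leq cr^2\sqrt\Delta$.
\end{proposition}

\begin{proposition}\label{prop-lower}
There is a constant $c$ with the following property. Let $0<\epsilon<1$. If $\Delta_1$ is sufficiently large in terms of $\epsilon$, then for all integers $w\geq c$,
$$h^0(A(w))\geq\tfrac12(1-\epsilon)r^2dw^2-cr^2w.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-good}]
Take $w=12u\leq24\lambda\sqrt\Delta$ and $\epsilon=1/(288d\lambda^2)$, so that $\frac12\epsilon dw^2\leq\Delta$. Riemann-Roch and Proposition \ref{prop-upper} give
$$h^0(A(w))\leq\tfrac12r^2dw^2-2r^2\Delta+cr^2\sqrt\Delta.$$
Comparing with Proposition \ref{prop-lower} yields $\Delta\leq c\sqrt\Delta$. This is false when $\Delta_1$ is large.
\end{proof}

\section{Restriction to curves}\label{sec-curves}

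In this section, we show that $V$ has no very negative quotients on curves of small degree. We then record what we need about the tangent space of $W$.

\begin{lemma}\label{lem-hecke}
There is a constant $\kappa_0$ with the following property. If $\Gamma$ is a nonzero effective divisor of degree $\gamma=\Gamma\cdot H\leq\sqrt\Delta/\kappa_0$, then
$$H^1(V(k)|_\Gamma)=H^1(V^*(k)|_\Gamma)=0\qquad\text{for all }k\geq\kappa_0\gamma.$$
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $V$. We show that the bundles in $\cM_0(v)$ for which the vanishing fails lie in countably many families of dimension at most $f(v)-2$.

Suppose that $H^1(V(k)|_\Gamma)\neq0$. Serre duality gives a nonzero map $V(k)|_\Gamma\to\omega_\Gamma$. Its image has finite colength in $\omega_{\Gamma'}$ for some divisor $\Gamma'\leq\Gamma$, and
$$\chi(\omega_{\Gamma'})=\tfrac12\Gamma'\cdot(\Gamma'+K)\leq c\gamma\,\Gamma'\cdot H.$$
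Let $B$ be a pure one-dimensional quotient of $V|_\Gamma$ that minimizes $\chi(B)/(c_1(B)\cdot H)$. Write $m=c_1(B)\cdot H$ and $\chi(B)=-\kappa m$. Then
$$m\leq r\gamma\qquad\text{and}\qquad\kappa\geq k-c\gamma\geq(\kappa_0-c)\gamma.$$

The kernel $V'$ of $V\to B$ is locally free. Let $v'$ be its class and $\Delta'$ its discriminant. Since $V(-\Gamma)\subset V'\subset V$, it lies in $\cM_\gamma(v')$. As $c_1(B)$ is effective and $\nu$ is bounded, both $\chi(V,B)$ and $\chi(B,V)$ are within $crm$ of $-r\kappa m$. Moreover, $-\chi(B,B)=c_1(B)^2\leq m^2\leq rm\gamma$. Expanding $\chi(V',V')$ gives
$$y:=r^2(\Delta-\Delta')\geq rm(\kappa-c\gamma),$$
which is positive if $\kappa_0$ is large.

We first bound the number of moduli of $V'$. If $\Delta'\geq\Delta/2$, then Lemma \ref{lem-filtration} applies to $v'$ with $b=\gamma$ when $\kappa_0$ is large. By the minimality of $v$, we get $\dim\cM_\gamma(v')\leq f(v')$. If $\Delta'<\Delta/2$, then $y>r^2\Delta/2$, and the error term $c(\gamma+1)^2r^2$ in \eqref{eq-crude} is at most $y/4$. In both cases,
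$$\dim\cM_\gamma(v')\leq f(v)-2y+y/4.$$

Given $V'$, the bundle $V$ is determined by the subsheaf $V^*\subset V'^*$, whose quotient is $\mathcal{E}xt^1(B,\OO_X)$. The tangent space of the Quot scheme at this point is $\Ext^1(B,V)$, of dimension $-\chi(B,V)+\hom(V,B\te K)$. The minimality of $B$ gives $\Hom(V,B(-1))=0$. A general curve in $|H|$ cuts $B$ in a sheaf of length $m$, so $\hom(V,B(j))\leq(j+1)rm$ for $j\geq0$. Since $B\te K$ embeds in $B(j)$ for a constant $j$, we conclude that
$$\ext^1(B,V)\leq r\kappa m+crm\leq y+crm\gamma.$$
Hence $V$ depends on at most $f(v)-\frac34y+crm\gamma$ parameters. This is at most $f(v)-2$ if $\kappa_0$ is large.
\end{proof}

\begin{corollary}\label{cor-spread}
For every smooth curve $C\in|H|$, the Harder-Narasimhan slopes of $V|_C$, $V^*|_C$ and $A|_C$ lie in $[-c,c]$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem-hecke}, there is a constant $k$ such that every quotient bundle $Q$ of $V|_C$ or $V^*|_C$ has $\chi(Q(k))\geq0$. This bounds the slopes of $V|_C$ on both sides, and hence those of $A|_C$.
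\end{proof}

\begin{lemma}\label{lem-tangent}
There is a subspace $T\subset H^1(A)$ of codimension at most $cr^2$ with the following property. For all $\xi\in T$ and all integers $j$,
\begin{enumerate}
\item $\xi s=0$ in $H^1(V(j))$ for every $s\in H^0(V(j))$,
\item $\sigma\xi=0$ in $H^1(V^*(j))$ for every $\sigma\in H^0(V^*(j))$, and
\item $[\psi,\xi]=0$ in $H^1(A\te K(j))$ for every $\psi\in H^0(A\te K(j))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a smooth chart of the smooth locus of $W$, and let $T$ be the image of the Kodaira-Spencer map at a very general point. Near this point each of the spaces of sections has constant dimension, so every section extends along the family. The classes in (1)--(3) are the first-order obstructions to extending. Since $V$ is simple, $\dim T=\dim W+1\geq e(v)$. Hence $T$ has codimension at most $\ext^2(V,V)+1\leq cr^2$.
\end{proof}

\section{Approximate regularity}\label{sec-regularity}

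In this section, we prove Proposition \ref{prop-upper}. We first bound the cohomology of $V$ and $V^*$, and then pass to their tensor product. Put $u=\lceil\lambda\sqrt\Delta\rceil$ with $\lambda\geq1$. Write $\langle\sigma,s\rangle\in H^0(\OO_X(2u))$ for the pairing of $\sigma\in H^0(V^*(u))$ and $s\in H^0(V(u))$.

\begin{lemma}\label{lem-fixed}
The following holds if $\lambda$ is a sufficiently large constant. Let $s_1,\dots,s_i\in H^0(V(u))$ with $0\leq i\leq r/\lambda^2$, and let $\Sigma\subset H^0(V^*(u))$ be the space of sections that pair to zero with all of them. Then the sections $\langle\sigma,s\rangle$ with $\sigma\in\Sigma$ and $s\in H^0(V(u))$ are not all zero, and their fixed divisor $\Gamma$ has degree at most $\sqrt\Delta/\kappa_0$.
\end{lemma}
\begin{proof}
In this proof, $c$ does not depend on $\lambda$. The codimension of $\Sigma$ is at most $i\,h^0(\OO_X(2u))\leq cr\Delta$.

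Let $C\in|H|$ be general. Filter $H^0(V(u))$ and $\Sigma$ by the order of vanishing along $C$. The graded pieces are subspaces
$$U_k\subset H^0(V(k)|_C),\qquad\Sigma_k\subset H^0(V^*(k)|_C)\qquad(k\leq u).$$
By Corollary \ref{cor-spread}, there is a constant $k_1$ such that $V(k)|_C$ has no $H^0$ for $k<-k_1$ and no $H^1$ for $k>k_1$. Therefore
$$\sum_{k\leq u}h^0(V(k)|_C)\leq cr+\chi(V(u))-\chi(V(k_1))\leq h^0(V(u))+cr\Delta,$$
where we used $H^2(V(u))=0$. The same holds for $V^*$. So the codimensions of all the $U_k$ and $\Sigma_k$ add up to at most $cr\Delta$. Choose $k\in[u/2,u]$ such that the codimensions of $U_k$ and $\Sigma_k$ add up to at most $cr\Delta/u$.

The pairings of $\Sigma_k$ with $U_k$ vanish on $\Gamma\cap C$. Let $Z$ be a subdivisor of $\Gamma\cap C$ of degree $n=\min(\Gamma\cdot H,\lfloor u/4\rfloor)$. If all the pairings are zero, let $Z$ be any effective divisor on $C$ of degree $n=\lfloor u/4\rfloor$. By Corollary \ref{cor-spread}, the sections of $V(k)|_C$ and $V^*(k)|_C$ surject onto $V(k)|_Z$ and $V^*(k)|_Z$. These two spaces have dimension $rn$ and are dual to each other, and the images of $U_k$ and $\Sigma_k$ are orthogonal. Hence $rn\leq cr\Delta/u$, so $n\leq c\sqrt\Delta/\lambda$. For large $\lambda$, this is less than both $\lfloor u/4\rfloor$ and $\sqrt\Delta/\kappa_0$.
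\end{proof}

We now fix $\lambda$ as in the lemma.

\begin{lemma}\label{lem-h1}
For all $j\geq5u$, we have $h^1(V(j))\leq cr$ and $h^1(V^*(j))\leq cr$.
\end{lemma}
\begin{proof}
By symmetry we only treat $V$. Write $j=k+2u$ with $k\geq3u$, and put $h=h^1(V(j))$.

In the situation of Lemma \ref{lem-fixed}, choose two general pairings $\theta=\langle\sigma,s\rangle$ and $\theta'=\langle\sigma',s'\rangle$. Their greatest common divisor is $\Gamma$. After removing it, they become sections of $L=\OO_X(2uH-\Gamma)$ with finitely many common zeros. Since $H^2(V(k)\te L^{-1})=0$ by semistability, their Koszul complex shows that $H^1(V(k))^{\oplus2}\to H^1(V(k)\te L)$ is surjective. The map $H^1(V(k)\te L)\to H^1(V(j))$ is surjective by Lemma \ref{lem-hecke}. So one of $\theta,\theta'$ induces a map $H^1(V(k))\to H^1(V(j))$ of rank at least $h/2$.

Repeating this choice, we obtain $R=\lceil r/\lambda^2\rceil$ pairs $(\sigma_i,s_i)$ such that $\langle\sigma_i,s_l\rangle=0$ for $l<i$, and each $\langle\sigma_i,s_i\rangle$ induces a map of rank at least $h/2$. Consider the composite
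$$H^1(V(k))^{\oplus R}\longrightarrow H^1(A(k+u))\longrightarrow H^1(V(j))^{\oplus R},$$
where the first map is $(\alpha_i)\mapsto\sum\alpha_i\te\sigma_i$ and the second is $\xi\mapsto(\xi s_l)$. The composite is block triangular, so it has rank at least $Rh/2$.

Let $z$ be the equation of a smooth curve $C\in|H|$. By Lemma \ref{lem-tangent}, the second map kills $z^{k+u}T$. By Corollary \ref{cor-spread}, the codimension of this subspace is at most
$$cr^2+\sum_{i\geq1}h^1(A(i)|_C)\leq cr^2.$$
Hence $Rh/2\leq cr^2$, and $h\leq cr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-upper}]
Let $\cI$ be the ideal of the diagonal in $X\times X$. Fix a resolution $\cdots\to P_2\to P_1\to\cI\to0$ in which $P_i$ is a direct sum of copies of $\OO(-a_i,-a_i)$. We may assume that $a_1,a_2,a_3\leq u$. Put $j=6u$ and $\mathcal F=V(j)\boxtimes V^*(j)$. There is an exact sequence
$$H^1(\mathcal F)\to H^1(A(2j))\to H^2(\mathcal F\te\cI).$$
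The last term has dimension at most $\sum_{i=1}^3h^{i+1}(\mathcal F\te P_i)$. The bundles $V(j-a_i)$ and $V^*(j-a_i)$ have no $H^2$. By the K\"unneth formula and Lemma \ref{lem-h1}, this sum is at most
$$c\,h^1(V(j-a_1))\,h^1(V^*(j-a_1))\leq cr^2.$$

It remains to bound the image of $H^1(V(j))\te H^0(V^*(j))$ in $H^1(A(2j))$, since the other K\"unneth summand is symmetric. Let $z$ define a smooth curve $C\in|H|$, and let $x\in H^0(\OO_X(1))$ be nonzero on $C$. Let $N_k$ be the image of $H^0(V^*(k))$ in $H^0(V^*(k)|_C)$. Multiplication by $x$ embeds $N_{k-1}$ in $N_k$. For each $k\leq j$, choose sections of $V^*(k)$ that restrict to a basis of a complement of $xN_{k-1}$ in $N_k$. The total number of chosen sections is
$$\dim N_j\leq h^0(V^*(j)|_C)\leq crj,$$
and their products with monomials in $x$ and $z$ span $H^0(V^*(j))$. Therefore the image lies in the sum of the spaces $H^1(V(2j-k))\te\sigma$, where $\sigma\in H^0(V^*(k))$ runs over the chosen sections. By Lemma \ref{lem-h1}, this sum has dimension at most $cr^2j\leq cr^2\sqrt\Delta$.
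\end{proof}

\section{Twisted endomorphisms}\label{sec-endo}

In this section, we prove Proposition \ref{prop-lower}. A section $\psi\in H^0(A\te D)$, where $D$ is a line bundle, defines an $r\times r$ matrix over $\C(X)$ once we trivialize $V$ and $D$ generically. Let $z(\psi)$ be the dimension of its centralizer. By the Jordan normal form, $z(\psi)$ is at most $r$ times the largest dimension of an eigenspace over $\overline{\C(X)}$. We first show that a section with small centralizer forces the existence of many other sections.

\begin{lemma}\label{lem-bootstrap}
Let $D=K(j)$ for some integer $j$, and let $\psi\in H^0(A\te D)$. Then for all $t\geq1$,
$$h^0(A\te D(t))\geq\tfrac12\big(r^2-z(\psi)\big)dt^2-cr^2t.$$
\end{lemma}
\begin{proof}
Let $C\in|H|$ be general, let $\Gamma=tC$, and put $U=H^0(A(t)|_\Gamma)$. By Riemann-Roch, $\dim U\geq\frac12r^2dt^2-cr^2t$. Consider the map
$$\ad\psi:U\to H^0(A\te D(t)|_\Gamma).$$
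The sheaf $A(t)|_\Gamma$ has a filtration with quotients $A(i)|_C$ for $1\leq i\leq t$, which is compatible with $\ad\psi$. The kernel of $\ad\psi$ on $A(i)|_C$ is a subbundle of rank $z(\psi)$. By Corollary \ref{cor-spread}, it has at most $z(\psi)(id+c)$ sections. So the kernel of $\ad\psi$ on $U$ has dimension at most $\frac12z(\psi)dt^2+cr^2t$.

Let $\partial:U\to H^1(A)$ be the connecting map. The subspace $\partial^{-1}(T)$ has codimension at most $cr^2$ in $U$. For $\xi\in\partial^{-1}(T)$, the obstruction to extending $[\psi,\xi]$ from $\Gamma$ to $X$ is $[\psi,\partial\xi]\in H^1(A\te D)$. It vanishes by Lemma \ref{lem-tangent}. Thus $h^0(A\te D(t))\geq\dim\ad\psi(\partial^{-1}(T))$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-eigen}
Let $0<\epsilon<1$, and suppose that $V$ is $b$-stable with $b\geq|D\cdot H|/\epsilon^2$. If $\psi\in H^0(A\te D)$ has $z(\psi)>\epsilon r^2$, then $\psi$ satisfies an irreducible polynomial over $\C(X)$ of degree less than $1/\epsilon$.
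\end{lemma}
\begin{proof}
Some eigenvalue has an eigenspace of dimension greater than $\epsilon r$. The same is true of its conjugates, so its minimal polynomial $p$ has degree $m<1/\epsilon$. The eigenvalues are locally integral over $\OO_X$, so the coefficients of $p$ are regular sections of powers of $D$. We obtain a map $p(\psi):V\to V\te D^m$ whose kernel $F$ has rank greater than $\epsilon r$. If $p(\psi)\neq0$, then $\mu(V/F)\leq\mu(V)+mD\cdot H$ by semistability. Hence
$$\mu(V/F)-\mu(F)=\frac r{\rk F}\big(\mu(V/F)-\mu(V)\big)\leq\frac{|D\cdot H|}{\epsilon^2},$$
contrary to $b$-stability.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lower}]
Since $V$ is obstructed, there is a nonzero traceless section $\varphi\in H^0(A\te K)$. It is not a scalar, so Lemma \ref{lem-eigen} with $\epsilon=1/2$ gives $z(\varphi)\leq r^2/2$. By Lemma \ref{lem-bootstrap}, there is a constant $t_0$ such that $D=K(t_0)$ satisfies
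$$h^0(A\te D)\geq r^2.$$

Now let $\epsilon$ be given, and put $N=\lceil1/\epsilon\rceil$. By \S\ref{ss-setup}, we may assume that
$$r^2>\sum_{i=1}^Nh^0(D^i)$$
and that $V$ is $b$-stable with $b\geq|D\cdot H|/\epsilon^2$. The conditions $\tr\psi^i=0$ for $1\leq i\leq N$ amount to fewer than $r^2$ homogeneous equations on $H^0(A\te D)$. They therefore have a nonzero solution $\psi$.

We claim that $z(\psi)\leq\epsilon r^2$. Otherwise, $\psi$ satisfies an irreducible polynomial $p$ of degree $m\leq N$ by Lemma \ref{lem-eigen}. The characteristic polynomial of $\psi$ is then a power of $p$, so the first $m$ power sums of the roots of $p$ vanish. This forces $p(x)=x$ and $\psi=0$, a contradiction.

Choose a constant $k_0$ such that $k_0H-D$ is effective. Then $H^0(A\te D(w-k_0))$ embeds in $H^0(A(w))$. Applying Lemma \ref{lem-bootstrap} to $\psi$ with $t=w-k_0$ proves the proposition.
\end{proof}

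This completes the proofs of Theorem \ref{thm-good} and Corollary \ref{cor-normal}.

\section{Irreducibility}\label{sec-irred}

In this section, we finish the proofs of Theorems \ref{thm-main} and \ref{thm-stack}. For $\Delta\geq\Delta_1(b)$, the connected components of $\cM_b(v)$ are irreducible, and they correspond bijectively to those of $\cM_0(v)$. So it suffices to prove connectedness, and we may allow any bounded spread.

\subsection{Reaching the boundary}
The next lemma is O'Grady's argument \cite{OGrady}. It becomes uniform in the rank because we only have to stay in a connected component.

\begin{lemma}\label{lem-boundary}
There are constants $b_0$ and $\Delta_2$ such that, for $r\geq2$ and $\Delta\geq\Delta_2$, every connected component of $\cM_{b_0}(v)$ contains a sheaf that is not locally free.
\end{lemma}
\begin{proof}
Fix a smooth curve $C\in|aH|$ of genus $g\geq2$ with $C^2-g+1\geq2$, and put $b_0=2C\cdot H$. Choose $\Delta_2\geq\Delta_1(b_0)+1$ such that $e(v)>r^2(g-1)$ whenever $\Delta\geq\Delta_2$. Suppose that a component $\cN$ consists of locally free sheaves.

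We claim that some semistable $V\in\cN$ has a restriction to $C$ that is not stable. Suppose not. The Gieseker semistable members of $\cN$ then form a projective component of $M(v)$ of dimension $e(v)+1$, consisting of stable bundles. It maps to the moduli space of stable bundles on $C$, which has smaller dimension, so some complete curve is contracted. By Tsen's theorem, we obtain a nonconstant family $\cV$ over a smooth complete curve $S$. After a twist, we have an isomorphism $\cV|_{C\times S}\cong V_0|_C\boxtimes\OO_S$ that is the identity over a point $s_0\in S$.

Suppose that this isomorphism has been extended to $kC\times S$. Since $H^0(\sEnd V_0(-kC)|_C)=0$, the obstruction to extending it further lies in
$$H^1\big(C\times S,\sEnd V_0(-kC)|_C\boxtimes\OO_S\big)=H^1\big(C,\sEnd V_0(-kC)|_C\big).$$
It can be computed over $s_0$, where it vanishes, and the extension is again the identity over $s_0$. Hence $\cV_s|_{kC}\cong V_0|_{kC}$ for all $s$ and $k$. For large $k$, this isomorphism lifts to a nonzero map of stable bundles on $X$. So $\cV_s\cong V_0$ for all $s$, a contradiction that proves the claim.

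Take $V$ as in the claim, and an exact sequence of bundles $0\to F\to V|_C\to Q\to0$ with $\mu(F)\geq\mu(Q)$ and $0<\rho=\rk F<r$. The kernel $V'$ of $V\to Q$ fits in an exact sequence
$$0\to Q(-C)\to V'|_C\to F\to0.$$
Let $Y$ be an irreducible component of the Quot scheme of $V'|_C$ through the quotient $F$. Then
$$\dim Y\geq\chi(Q(-C),F)\geq\rho(r-\rho)(C^2-g+1)>\rho(r-\rho).$$
For $y\in Y$, let $F_y$ be the corresponding quotient, and put $V_y=\ker(V'\to F_y)(C)$. This family contains $V$, and $V(-C)\subset V_y\subset V(C)$. It therefore lies in $\cN$. So every $V_y$ is locally free, and every $F_y$ is locally free on $C$.

Each point $x\in C$ now gives a morphism from $Y$ to the Grassmannian of rank $\rho$ quotients of $V'_x$. For dimension reasons, it contracts a complete curve. The degree of the Pl\"ucker bundle on this curve is independent of $x$, so the curve is contracted for every $x$. The quotient $F_y$ is then constant along the curve, which is absurd.
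\end{proof}

\subsection{Splitting the rank}
Fix a class $v$ with large discriminant $\Delta$. Let $E$ be a torsion-free sheaf of bounded spread with the same rank and first Chern class as $v$, and with $\Delta(E)\leq\Delta$. By \S\ref{ss-elem}, the subsheaves of $E$ of class $v$ lie in a single connected component, which we denote by $[E]$. This component does not change in either of the following situations:
\begin{enumerate}
\item $E$ moves in a connected family of sheaves of bounded spread.
\item $E$ is replaced by a subsheaf of finite colength and discriminant at most $\Delta$.
\end{enumerate}
All the spreads that occur below are bounded by one constant $b$, and we assume that $\Delta\geq\Delta_1(b)$.

For any rank $r$ and first Chern class $c_1$, we can find $r$ line bundles whose classes add up to $c_1$ and lie within a constant distance of $c_1/r$. To do so, round the coordinates of $c_1/r$ up or down in a basis of $\NS(X)$ modulo torsion, and correct one summand by a torsion class. We call the direct sum a \emph{standard sheaf}. Its spread and the absolute value of its discriminant are bounded by constants.

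\begin{lemma}\label{lem-split}
Let $V$ be semistable of rank $r\geq2$ with $\Delta(V)\leq\Delta_2$. There is an exact sequence $0\to F\to V\to G\to0$ of torsion-free sheaves such that
\begin{enumerate}
\item $F$ and $G$ have rank at least $r/c$ and spread at most $c$, and
\item $\Delta(F)$, $\Delta(G)$, $\nu(F)-\nu(V)$ and $\nu(G)-\nu(V)$ are bounded by constants.
\end{enumerate}
\end{lemma}
\begin{proof}
Twist so that $\nu(V)$ is bounded. For a suitable constant $m$, Riemann-Roch gives $h^0(V(m))\geq r$. By Lemma \ref{lem-hom}, the sections of $V(m)$ generate a subsheaf of rank at least $r/c$. Thus $V$ contains $F_0=\OO_X(-m)^{\oplus\rho}$ for some $\rho$ with $r/c\leq\rho\leq r/2$. For a large constant $b_1$, we have $\theta_{b_1}(F_0)\geq b_1\rho/4$.

Let $F$ maximize $\theta_{b_1}$, and put $G=V/F$. Since $\mu(F)\leq\mu(V)$, we get $\rk F\cdot\rk G/r\geq\rho/4$. Together with Lemma \ref{lem-optimal}, this proves (1). It follows that $\Delta(F)$ and $\Delta(G)$ are bounded below, and that $\nu(F)-\nu(G)$ has bounded degree. Now \eqref{eq-disc} and the Hodge index theorem give (2).
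\end{proof}

\begin{proposition}\label{prop-irred}
There is a constant $\Delta_3$ such that $\cM_0(v)$ is nonempty and irreducible whenever $\Delta\geq\Delta_3$.
\end{proposition}
\begin{proof}
A standard sheaf has subsheaves of class $v$, so $\cM_0(v)$ is nonempty by Corollary \ref{cor-normal}. We prove irreducibility by induction on $r$. The conditions we impose on $\Delta_3$ will not depend on $r$. For $r=1$, the claim follows from the irreducibility of $\Pic^0(X)$ and of the Hilbert scheme of points. Let $r\geq2$.

\emph{Step 1: every component has the form $[V]$ with $V$ semistable and $\Delta(V)<\Delta_2$.} Suppose that a component is $[E]$ with $E$ semistable and $\Delta(E)\geq\Delta_2$. By Lemma \ref{lem-boundary}, we can move $E$ to a sheaf of spread at most $b_0$ that is not locally free. This sheaf has colength one in a subsheaf of its double dual, whose discriminant is $\Delta(E)-1/r\geq\Delta_1(b_0)$. By Corollary \ref{cor-normal}, we can move the latter sheaf to a semistable one. We repeat until the discriminant drops below $\Delta_2$.

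\emph{Step 2: every component is represented by a sum of line bundles.} Take $V$ as in Step 1, and $F$ and $G$ as in Lemma \ref{lem-split}. Scaling the extension class gives $[V]=[F\oplus G]$. Choose $F'\subset F$ of colength $r(\Delta-\Delta(V))$, so that $F'\oplus G$ has class $v$. Since $r/\rk F\geq1+1/c$,
$$\Delta(F')\geq-c+(1+1/c)(\Delta_3-\Delta_2)\geq\Delta_3$$
if $\Delta_3$ is a large enough constant. Let $F_1$ be a standard sheaf with the rank and first Chern class of $F$. By induction and Corollary \ref{cor-normal}, we can connect $F'$ to a subsheaf of finite colength in $F_1$ through sheaves of bounded spread. Therefore $[V]=[F_1\oplus G]$.

The discriminant of $F_1\oplus G$ is bounded by a constant. So the same argument replaces $G$ by a standard sheaf $G_1$. We conclude that $[V]=[L_1\oplus\cdots\oplus L_r]$, where the classes of the line bundles $L_i$ lie in a coordinate box of constant size around $\nu$.

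\emph{Step 3: all such sums give the same component.} Consider two lists of $r$ classes in the box with the same sum. We can pass from one to the other by repeatedly transferring a basis vector or a torsion class from one entry to another, without leaving the box. Each transfer replaces $L_i\oplus L_j$ by a sum $L_i'\oplus L_j'$ with the same first Chern class. By Theorem \ref{thm-classical} in rank two and Corollary \ref{cor-normal}, these two bundles have subsheaves of bounded colength that are connected through sheaves of bounded spread. All the intermediate sums have bounded discriminant, so the transfer does not change the component if $\Delta_3$ is large. Since $\Pic^0(X)$ is connected, only the classes of the $L_i$ matter. Hence there is only one component.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-stack}]
Theorem \ref{thm-stack} follows from Corollary \ref{cor-normal} and Proposition \ref{prop-irred}. The Gieseker semistable sheaves form a nonempty open substack of $\cM_0(v)$, with good moduli space $M(v)$. Hence $M(v)$ is irreducible and normal. Over the stable locus the stack is a $\mathbb G_m$-gerbe, so this locus is a local complete intersection of dimension $e(v)+1$.
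\end{proof}

\section{Interpolation for stable bundles}\label{sec-interp}

In this last section, we deduce the two corollaries. By Theorem \ref{thm-stack} and semicontinuity, it is enough in each case to find one sheaf of bounded spread with the desired cohomology. The constructions are those used on the plane in \cite{GH,CH}.

\begin{proof}[Proof of Corollary \ref{cor-BN}]
Let $F$ be a standard sheaf with the rank and first Chern class of $v$. If $m_0$ is large, then $L-K$ is ample for every summand $L$ of $F$, so $F$ has no higher cohomology. Pass repeatedly to general subsheaves of colength one until the class becomes $v$. By \S\ref{ss-elem}, the group $H^2$ stays zero, and $H^1$ stays zero until $H^0$ vanishes. The resulting sheaf has bounded spread and at most one nonzero cohomology group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-interp}]
The hypothesis on $Z$ gives $H^1(E_0)=0$, and semistability gives $H^2(E_0(k))=0$ for $k\geq-1$. Let $C\in|H|$ be a smooth curve disjoint from $Z$. Then $H^1(E_0|_C)=0$, so $H^1(E_0(k)|_C)=0$ for all $k\geq0$. By induction on $k$, the sheaf $E_0(k)\te\cI_Z$ has no higher cohomology for $k\geq0$.

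Put $k=\lfloor t\rfloor$. If $r$ is sufficiently divisible, there are integers $a,a'\geq0$ such that
$$F=E_0(k)^{\oplus a}\oplus E_0(k+1)^{\oplus a'}$$
has rank $r$ and total slope $\nu$. Its spread is at most $d$. Perform $h^0(F\te\cI_Z)$ general elementary modifications at points outside $Z$. We obtain a sheaf $F'$, locally free near $Z$, such that $F'\te\cI_Z$ has no cohomology. In particular, $\Delta(F')=P(\nu)-n$. Let $v$ be the class of $F'$. Among sheaves that are locally free near $Z$, the vanishing is an open condition. By Theorem \ref{thm-stack} with $b=d$, it holds for the general member of $\cM_d(v)$, which is a stable bundle.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CH} I. Coskun and J. Huizenga, Interpolation, Bridgeland stability and monomial schemes in the plane, \emph{J. Math. Pures Appl.} \textbf{102} (2014), 930--971.

\bibitem{CHK} I. Coskun, J. Huizenga and J. Kopper, Disconnected moduli spaces of stable bundles on surfaces, \emph{Bull. Lond. Math. Soc.} \textbf{54} (2022).

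\bibitem{Donaldson} S. K. Donaldson, Polynomial invariants for smooth four-manifolds, \emph{Topology} \textbf{29} (1990), 257--315.

\bibitem{DLP} J.-M. Dr\'ezet and J. Le Potier, Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{18} (1985), 193--243.

\bibitem{EL} G. Ellingsrud and M. Lehn, Irreducibility of the punctual quotient scheme of a surface, \emph{Ark. Mat.} \textbf{37} (1999), 245--254.

\bibitem{Friedman} R. Friedman, \emph{Algebraic surfaces and holomorphic vector bundles}, Springer, 1998.

\bibitem{GL1} D. Gieseker and J. Li, Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces, \emph{J. Differential Geom.} \textbf{40} (1994), 23--104.

\bibitem{GL2} D. Gieseker and J. Li, Moduli of high rank vector bundles over surfaces, \emph{J. Amer. Math. Soc.} \textbf{9} (1996), 107--151.

\bibitem{GH} L. G\"ottsche and A. Hirschowitz, Weak Brill-Noether for vector bundles on the projective plane, in \emph{Algebraic geometry (Catania, 1993/Barcelona, 1994)}, Dekker, 1998, 63--74.

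\bibitem{HirschowitzLaszlo} A. Hirschowitz and Y. Laszlo, Fibr\'es g\'en\'eriques sur le plan projectif, \emph{Math. Ann.} \textbf{297} (1993), 85--102.

\bibitem{Huizenga} J. Huizenga, Effective divisors on the Hilbert scheme of points in the plane and interpolation for stable bundles, \emph{J. Algebraic Geom.} \textbf{25} (2016), 19--75.

\bibitem{HuybrechtsLehn} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Langer} A. Langer, Moduli spaces and Castelnuovo-Mumford regularity of sheaves on surfaces, \emph{Amer. J. Math.} \textbf{128} (2006), 373--417.

\bibitem{MS} N. Mestrano and C. Simpson, Obstructed bundles of rank two on a quintic surface, \emph{Internat. J. Math.} \textbf{22} (2011), 789--836.

\bibitem{OGrady} K. G. O'Grady, Moduli of vector bundles on projective surfaces: some basic results, \emph{Invent. Math.} \textbf{123} (1996), 141--207.

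\bibitem{Walter} C. Walter, Irreducibility of moduli spaces of semi-stable sheaves on birationally ruled surfaces, in \emph{Algebraic geometry (Catania, 1993/Barcelona, 1994)}, Dekker, 1998, 201--211.

\bibitem{Yoshioka} K. Yoshioka, Moduli spaces of stable sheaves on abelian surfaces, \emph{Math. Ann.} \textbf{321} (2001), 817--884.

\bibitem{Zuo} K. Zuo, Generic smoothness of the moduli spaces of rank two stable vector bundles over algebraic surfaces, \emph{Math. Z.} \textbf{207} (1991), 629--643.

\end{thebibliography}

\end{document}
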